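\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.3cm,vmargin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\qq}{\mathfrak q}
\newcommand{\pp}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A minimal sphere without finite-time blow-up]{A minimal sphere without finite-time singularity formation for the harmonic map flow in dimension two}
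\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the harmonic map flow
\[
\pp_tu=\tau(u)\ \mbox{ in }\M\times(0,T),\qquad u(\cdot,0)=u_0,
\]
from a closed surface $\M$ into a closed Riemannian manifold $N$. By a theorem of Struwe, a finite-time singularity can occur only if $N$ contains a nonconstant harmonic two-sphere. We prove that the converse is false. We construct a smooth closed $15$-dimensional target which contains an embedded minimal two-sphere, and for which {\it every} solution, from {\it every} closed surface, is smooth for all time. No symmetry and no bound on the energy are assumed.

The sphere is a rational curve with very positive normal bundle, and the metric is perturbed at cubic order along it. Its Jacobi fields force each motion of a bubble to have a normal component, while the cubic term prevents a bubble from surviving a normal displacement. This yields a pointwise estimate for $\pp_tu$ near arbitrary bubble trees.
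\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Let $\M$ be a closed Riemannian surface and $N$ a closed Riemannian manifold. The harmonic map flow (HMF)
\begin{equation}\label{HMF}
\begin{cases}
\pp_tu=\tau(u)&\mbox{ in }\M\times(0,T),\\
u(\cdot,0)=u_0\in C^\infty(\M,N)&\mbox{ in }\M,
\end{cases}
\end{equation}
where $\tau$ is the tension field, is the gradient flow of $E[u]=\frac12\int_\M|\nabla u|^2$. Eells and Sampson \cite{ES} introduced it and proved global regularity for nonpositively curved targets. For general targets, Struwe \cite{St} showed that a solution can become singular only by concentrating a nonconstant harmonic map $S^2\to N$. The concentration is described by bubble trees; see Qing \cite{Q}, Ding--Tian \cite{DT}, Qing--Tian \cite{QT}, Lin--Wang \cite{LW} and Topping \cite{To1}, and more recently Jendrej--Lawrie--Schlag \cite{JLS} and Rupflin--Waldron--Woodward \cite{RWW}.

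For the round sphere, finite-time blow-up was first proved by Chang, Ding and Ye \cite{CDY}. Solutions with precise rates were constructed by Rapha\"el--Schweyer \cite{RS} and, without symmetry, by D\'avila--del Pino--Wei \cite{DPW}. Topping \cite{To2} found singularities of a different kind for a warped product target. In the presence of harmonic spheres, global regularity is known for restricted classes of data, notably for equivariant maps into $S^2$ of higher equivariance; see Gustafson--Nakanishi--Tsai \cite{GNT}, Kim--Merle \cite{KM} and Samuelian \cite{Sa}.

These results leave open whether Struwe's condition characterizes the targets with global regularity:
\begin{center}
{\it If $N$ contains a nonconstant harmonic two-sphere, does some solution of \eqref{HMF} blow up in finite time?}
\end{center}
The same question arises for energy-critical wave maps, where Sterbenz and Tataru \cite{ST} proved that harmonic spheres are necessary for blow-up. In that setting an affirmative answer is conjectured. Colbrook \cite{Co} has recently proved it for all targets of dimension two or three, and for generic metrics in higher dimensions.

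\subsection{Main results}

We show that for HMF the answer is negative.

\begin{theorem}\label{thm1}
There exists a smooth closed Riemannian manifold $N$ of dimension $15$, containing an embedded minimal two-sphere $\Sigma$, with the following property. For every closed Riemannian surface $\M$ and every $u_0\in C^\infty(\M,N)$, the solution of \eqref{HMF} is smooth on $\M\times[0,\infty)$.
\end{theorem}

In isothermal coordinates the flow reads
\begin{equation}\label{loc}
a(x)\,\pp_tu=\tau(u),
\end{equation}
where $a>0$ and $\tau$ is now computed in the Euclidean metric. Theorem \ref{thm1} is deduced from the following local statement.

\begin{theorem}\label{thm2}
Let $N$ be the manifold constructed in Section \ref{sec-target}, and let $a_n\to a>0$ smoothly on $B_r\subset\R^2$. Let $u_n:B_r\times(-r^2,r^2)\to N$ be smooth solutions of $a_n\pp_tu_n=\tau(u_n)$ with
\[
\sup_{n,t}\Big(\int_{B_r}|\nabla u_n|^2+\|\pp_tu_n\|_{L^\infty(B_r)}\Big)<\infty,
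\qquad \iint|\pp_tu_n|^2\to0 .
\]
Then $\pp_tu_n(0,0)\to0$.
\end{theorem}

The point is that the maps $u_n$ may concentrate any bubble tree at the origin. We also obtain information at infinite time.

\begin{corollary}\label{cor}
Every solution in Theorem \ref{thm1} satisfies
\[
\|\pp_tu(t)\|_{L^\infty}\to0,\qquad \log\big(1+\|\nabla u(t)\|_{L^\infty}\big)=o(t)\quad\mbox{ as }t\to\infty .
\]
\end{corollary}

\begin{remark}\noindent
\begin{enumerate}
\item By \cite{St}, the least energy of a harmonic sphere is a lower bound for the energy of solutions that blow up. For our target this bound is finite, and yet no amount of energy produces blow-up.
\item $N$ is obtained by changing a hyperbolic metric inside a ball. Its nonconstant harmonic spheres are exactly the branched covers of $\Sigma$, of any degree and either orientation.
\item The metric is not real-analytic, and we do not claim that the dimension is optimal. Our result does not decide the conjecture for wave maps.
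\end{enumerate}
\end{remark}

\subsection{Strategy and novelties in the construction}

We describe the mechanism informally. Normalize $|\pp_tu|\le1$ and consider a bubble of scale $\la\ll1$.

\subsubsection{A sphere with many Jacobi fields}
Near $\Sigma$, the target agrees to second order with $\mathbb{CP}^7\times\R$, and $\Sigma$ is a rational normal quintic. Each infinitesimal motion $W$ of a branched cover $f$ of $\Sigma$ then gives a rapidly decaying Jacobi field $BW$ whose tangential part is a {\it nonnegative} multiple of $W$. Testing the flow against $BW$ shows that a bubble cannot move along $\Sigma$ without also moving in the normal directions.

\subsubsection{A cubic term with a sign}
Wherever the bubble is attached, there is a Killing field which vanishes to fifth order at that point, and along which the cubic perturbation increases the energy. This gives a Riccati inequality: a normal displacement of size $\la$ destroys the bubble within a time of order $\la$. The required positivity is proved with constants {\it independent of the degree} of $f$, so that one target serves all energies.

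\subsubsection{Forces between bubbles}
Smaller bubbles of the opposite orientation may sit at branch points of $f$ and act on it at leading order. We do not estimate these forces. We show instead that they obey a {\it reciprocity law} between different times, which is enough to make the velocity vanish.

\subsection{Comments on other related problems and techniques}

Waldron \cite{Wa} proved that the four-dimensional Yang--Mills flow has no finite-time singularities, although it has bubbles. There the reason is the fast decay of instantons. The degree one bubbles in $N$ have the same slow decay as those in $S^2$, and the obstruction comes from the target.

Colbrook's construction \cite{Co} assumes that the translations span the $L^2$ kernel of the planar Jacobi operator. Our sphere violates this hypothesis at every point of attachment. The interaction of oppositely oriented bubbles, and the special role of branch points in it, were studied by Topping \cite{To1,To3}; see also Rupflin \cite{Ru}. Song and Waldron \cite{SW} used positivity of K\"ahler targets for almost holomorphic flows.

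We use several classical devices: conservation laws from Killing fields \cite{He}, the maximum principle in small balls and point selection \cite{JK,Sc}, and the derivation of weighted estimates from Liouville theorems \cite{Si}. The argument of Section \ref{sec-time} is a discrete relative of the convexity method of Agmon and Nirenberg \cite{AN}.

\subsection{Main steps of the proof}\

\noindent$\bullet$ {\bf The target.} In Section \ref{sec-target} we construct $N$ and classify its harmonic spheres.

\noindent$\bullet$ {\bf Weighted estimates.} In Section \ref{sec-weight} we show that a bubble of scale $\la$ is holomorphic or antiholomorphic up to $O(\la^2)$, and lies within $o(\la)$ of $\Sigma$.

\noindent$\bullet$ {\bf Regularity in time.} In Section \ref{sec-time} we show that its velocity is close to its average over times $\epsilon\la$. Hence the limiting velocity is tangent to $\Sigma$.

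\noindent$\bullet$ {\bf Reduced equations.} In Section \ref{sec-red} we prove that this velocity is zero.

\noindent$\bullet$ {\bf Completing the proof.} In Section \ref{sec-end} the maximum principle extends the conclusion to the necks, and the main results follow.

\section{Notations and preliminaries}

\begin{itemize}
\item We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $n$. We often omit the index $n$, and we pass to subsequences freely.
\item We identify $\R^2$ with $\C$. We fix a cut-off $\xi$ equal to $1$ on $B_1$ and to $0$ outside $B_2$, and set $\xi_L=\xi(\cdot/L)$.
\item $N$ is isometrically embedded in a Euclidean space, and $v=\pp_tu$.
\item A finite-energy harmonic map on $\C$ minus a finite set extends to a harmonic sphere, which is constant or a conformal branched immersion \cite{SU}.
\end{itemize}

We use the bubble tree theorem with the no-neck property. It is due to Qing and Tian \cite{QT}; see also \cite{LW}, and \cite{WWZ} for maps from a disc.

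\begin{prop}\label{tree}
Let $u_n:B_r\to N$ be smooth, with $\nabla u_n$ and $\tau(u_n)$ bounded in $L^2$. After passing to a subsequence and decreasing $r$, there are a continuous map $u_\infty$, nonconstant harmonic spheres $Q_1,\dots,Q_m$ $(m\ge0)$, and sequences $x_i\to0$, $\la_i\to0$ such that $u_n(x_i+\la_i\,\cdot)\to Q_i$ away from finitely many points,
\begin{equation}\label{orth}
\frac{\la_i}{\la_j}+\frac{\la_j}{\la_i}+\frac{|x_i-x_j|^2}{\la_i\la_j}\to\infty\quad\mbox{ for }i\ne j,
\end{equation}
\begin{equation}\label{noneck}
\Big\|u_n-u_\infty-\sum_{i=1}^m\Big[Q_i\Big(\frac{\cdot-x_i}{\la_i}\Big)-Q_i(\infty)\Big]\Big\|_{L^\infty(B_r)}\to0 .
\end{equation}
If $m\ge1$ and $y_n\to0$, then every limit point of $u_n(y_n)$ lies in $\bigcup_iQ_i(S^2)$.
\end{prop}

\begin{lemma}\label{small}
There are $\epsilon_0,A_0>0$ with the following properties. Let $u$ solve \eqref{loc} and take values in the ball of radius $\epsilon_0$ about $q\in N$, and put $\phi=\dist(u,q)^2$. Then
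\begin{equation}\label{subcal}
(a\pp_t-\Delta)\big(e^{A_0\phi}|v|^2\big)\le0 .
\end{equation}
If the domain is a backward parabolic cylinder of radius $r\le1$, then $|\nabla u|\lesssim1/r$ on the half cylinder. Harmonic spheres in such a ball are constant.
\end{lemma}

\begin{proof}
We have $(a\pp_t-\Delta)|v|^2\le-2|Dv|^2+C|\nabla u|^2|v|^2$. For small $\epsilon_0$ we also have $(a\pp_t-\Delta)\phi\le-|\nabla u|^2$ and $|\nabla\phi|\le2\epsilon_0|\nabla u|$. So the left side of \eqref{subcal} is at most
\[
e^{A_0\phi}|v|^2|\nabla u|^2\,(C-A_0+8A_0^2\epsilon_0^2),
\]
which is nonpositive for $A_0=2C$ and $\epsilon_0$ small. The same computation applies to the energy density, up to a zeroth order term. The inequality for $\phi$ gives $\iint|\nabla u|^2\lesssim r^2$ in the interior, and the mean value inequality gives the gradient bound. The last assertion follows from the convexity of $\phi$.
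\end{proof}

If $|\nabla u|\lesssim1/r$ on a backward cylinder of radius $r\le1$, then parabolic estimates for \eqref{loc} and its linearization give, on the half cylinder,
\begin{equation}\label{interior}
|\nabla^k\pp_t^lu|\lesssim r^{-k-2l},\qquad|\nabla^k\pp_t^lv|\lesssim r^{-k-2l}\sup|v| .
\end{equation}

\section{Construction of the target}\label{sec-target}

\subsection{The rational normal quintic}

Let $P=\mathbb{CP}^7$, with homogeneous coordinates $[Z_0:\dots:Z_5:\zeta_1:\zeta_2]$, and put $\mathcal N=|Z|^2+|\zeta|^2$. Let $\langle\cdot,\cdot\rangle$ be the Fubini--Study Hermitian form, conjugate linear in the second argument, and let $g=\Re\langle\cdot,\cdot\rangle$. Let $\Sigma\subset P$ be the curve
\[
Z_k=\binom5k^{1/2}y^k,\qquad\zeta_1=\zeta_2=0,\qquad y\in\C\cup\{\infty\}.
\]
The group $SU(2)$ acts by holomorphic isometries of $P$, transitively on $\Sigma$.

\begin{lemma}\label{sections}
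Let $p\in\Sigma$. The holomorphic sections of $\operatorname{Hom}(T\Sigma,TP|_\Sigma)$ that vanish at $p$ span the fibre at every other point. Moreover, there are such a section $B$ and a function $\mu$, positive on $\Sigma\setminus\{p\}$, with
\begin{equation}\label{B}
|B|+\mu\lesssim\dist(\cdot,p)^4,\qquad\langle V,BW\rangle=\mu\,\langle V,W\rangle\quad\mbox{ for }V,W\in T\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
By the Euler sequence the bundle is a quotient of $\mathcal O_{\mathbb{CP}^1}(3)^{\oplus8}$, which gives the first claim. For the second we may take $p=\{y=0\}$. In the chart $Z_0=1$ set $B\pp_y=y^4\,\pp/\pp Z_5$. Since $\mathcal N=(1+|y|^2)^5$ on $\Sigma$,
\[
|\pp_y|^2=\frac5{(1+|y|^2)^2},\qquad
\langle B\pp_y,\pp_y\rangle=\frac{5|y|^8}{(1+|y|^2)^5}-\frac{5|y|^{10}}{(1+|y|^2)^6},\qquad
|B\pp_y|^2=\frac{|y|^8(\mathcal N-|y|^{10})}{\mathcal N^2}.
\]
Thus $B$ is bounded, so it extends across $y=\infty$, and $\mu=|y|^8/(1+|y|^2)^4$.
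\end{proof}

\subsection{The metric near the sphere}

Let $F_l(Z)$ be quadrics generating the ideal of the quintic in $\mathbb{CP}^5$. The function
\[
\qq=\mathcal N^{-2}\sum_l|F_l(Z)|^2+\mathcal N^{-1}|\zeta|^2
\]
is comparable to $\dist(\cdot,\Sigma)^2$. Let $o_1=\{y=0\}$ and $o_2=\{y=\infty\}$. Put $Z_{(1)}=Z_0$, $Z_{(2)}=Z_5$, and $w_j=\zeta_j/Z_{(j)}$ near $o_j$.

Given $p\in\Sigma$, choose $j\in\{1,2\}$ so that $o_j$ is a pole farthest from $p$. Let $\ell(Z)$ be a linear form of norm one whose restriction to $\Sigma$ vanishes to fifth order at $p$. It vanishes nowhere else on $\Sigma$, and we fix its phase so that $\varphi=\ell/Z_{(j)}$ is positive at $o_j$. By compactness there are $c_0>0$ and smooth functions $\chi_1,\chi_2\ge0$ on $P$, supported near $o_1,o_2$ and positive at these points, such that for every $p$
\begin{equation}\label{phase}
\Re\varphi\ge c_0,\qquad|\Im\varphi|\le\tfrac12\Re\varphi\quad\mbox{ on }\operatorname{supp}\chi_j .
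\end{equation}
On a neighbourhood $\mathcal U$ of $\Sigma=\Sigma\times\{0\}$ in $P\times\R$ we define
\begin{equation}\label{metric}
G=(1+\psi)\,g+ds^2,\qquad
\psi=s^3+s\qq^2+\sum_{i=1}^2\chi_i\Big[(s+\Re w_i)^3+(\Re w_i)\big(|w_i|^2+\varepsilon\qq\big)\Big],
\end{equation}
where $\varepsilon>0$ is fixed in Proposition \ref{coercive}. Let $d$ denote the distance to $\Sigma$. Since $\psi=O(d^3)$, the sphere $\Sigma$ is minimal. Also
\begin{equation}\label{convex}
\pp_s\psi=3s^2+\qq^2+3\sum_i\chi_i(s+\Re w_i)^2>0\quad\mbox{ off }\Sigma .
\end{equation}

Write a solution of \eqref{loc} with values in $\mathcal U$ as $u=(\pi,s)$, and put $\Theta=|\pp\pi|\,|\bar\pp\pi|$. Then
\begin{equation}\label{system}
4D\bar\pp\pi=a\,\pp_t\pi+O(d^2|\nabla u|^2),\qquad\Delta s=a\,\pp_ts+O(d^2|\nabla u|^2),
\end{equation}
where $D$ is the covariant derivative of $g$ in the direction $\pp$. An {\it adapted chart} is a holomorphic chart $(\pi^1,\dots,\pi^7)$ in which $\Sigma$ is the first axis. In such a chart $(D\bar\pp\pi)^\alpha=\pp\bar\pp\pi^\alpha+\Gamma^\alpha_{\beta\gamma}\pp\pi^\beta\bar\pp\pi^\gamma$, so
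\begin{equation}\label{chart}
|\Delta\pi^\alpha|+|\Delta s|\lesssim|v|+\Theta+d^2|\nabla u|^2 .
\end{equation}

For $p,j,\ell$ as above, write $\ell(Z)=Z\cdot\bar e$. Let $K$ be the Killing field of $g$ generated by the skew-Hermitian flow $\dot\zeta_j=\ell(Z)$, $\dot Z=-\zeta_je$. Testing \eqref{loc} with $\vartheta K$, for a compactly supported function $\vartheta(x)$, gives
\begin{equation}\label{killing}
\int(1+\psi)\,\nabla\vartheta\cdot g(K,\nabla\pi)+\int\vartheta\,a(1+\psi)\,g(K,\pp_t\pi)+\frac12\int\vartheta\,(K\psi)|\nabla\pi|^2=0 .
\end{equation}
The field $K$ has a Hamiltonian $H$. Up to terms linear in $\bar\pp\pi$, the expression $\nabla\vartheta\cdot g(K,\nabla\pi)$ is the Jacobian of $\vartheta$ and $H(\pi)$, which integrates to zero. Hence
\begin{equation}\label{flux}
\Big|\int\nabla\vartheta\cdot g(K,\nabla\pi)\Big|\lesssim\int|\nabla\vartheta|\,|K|\,|\bar\pp\pi| .
\end{equation}

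Put $F=\Re(\bar\zeta_j\ell)/\mathcal N$. This function vanishes on $\Sigma$, and along $\Sigma$ we have $|K|=|dF|\lesssim\dist(\cdot,p)^5$. Moreover
\[
g(K,\cdot)=dF+O(d),\quad K\qq=2F+O(d^2),\quad Kw_j=\varphi+O(d^2),\quad Kw_i=O(d^2)\ \ (i\ne j).
\]
Therefore
\begin{equation}\label{Kpsi}
\begin{aligned}
K\psi={}&\chi_j\Big[\Re\varphi\,\big(3(s+\Re w_j)^2+|w_j|^2+\varepsilon\qq\big)+2\Re w_j\,\Re(\bar w_j\varphi)\Big]\\
&+2\varepsilon F\sum_i\chi_i\Re w_i+O(d^3).
\end{aligned}
\end{equation}
Let $\nu\Sigma$ be the holomorphic normal bundle of $\Sigma$ in $P$. The quadratic part of \eqref{Kpsi} is a quadratic form $\mathcal Q_p$ on $\nu\Sigma\oplus\R$. It has no pointwise sign, but it is positive in the following sense.

\begin{prop}\label{coercive}
There are $\varepsilon,c>0$ such that the following holds. Let $f:S^2\to\Sigma$ be holomorphic and nonconstant, of any degree, and let $p=f(\infty)$. Let $\sigma$ be a holomorphic section of $f^*\nu\Sigma$ over $\C$ with $|\sigma|=O(1+|z|^2)$, and let $S:\C\to\R$ be continuous. Then
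\[
\DD(\sigma,S):=\int_\C\mathcal Q_p(\sigma,S)|\nabla f|^2\ge c\int_\C\chi_j(f)\big(|\sigma|^2+S^2\big)|\nabla f|^2 .
\]
\end{prop}

\begin{proof}
Let $\mathsf r$ be the chordal distance to $p$ on $\Sigma$. We claim that every holomorphic section $\zeta$ of $f^*\mathcal O_P(1)$ over $\C$ with $|\zeta|=O(1+|z|^2)$ satisfies
\begin{equation}\label{obs}
\int_\C\mathsf r(f)^4|\zeta|^2|\nabla f|^2\le C_0\int_\C\chi_j(f)|\zeta|^2|\nabla f|^2,
\end{equation}
with $C_0$ independent of $f$, $p$ and $\zeta$.

Assume $\zeta\not\equiv0$. For $y\ne p$ put $\Xi(y)=\mathsf r(y)^4\sum_{f(z)=y}|\zeta(z)|^2$, counting multiplicities. Away from the branch values, the sum is locally a fixed smooth weight times a sum of squared moduli of holomorphic functions. Hence $\Delta_\Sigma\log\Xi\ge-C$ there, with an absolute constant. Since $\mathsf r(f(z))=O(1/|z|)$, the function $\Xi$ is bounded, so the inequality extends to all of $\Sigma$ in the sense of distributions. Let $\bar m$ be the mean of $\log\Xi$. Green's representation gives $\sup\log\Xi\le\bar m+C$ and $\|\log\Xi-\bar m\|_{L^1}\le C$. By Jensen's inequality, $\sup\Xi\le C\int_\Sigma\chi_j\Xi$. The area formula now gives \eqref{obs}.

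The coordinates $\zeta_1,\zeta_2$ are sections of $\mathcal O_P(1)$ vanishing on $\Sigma$. They define components of $\sigma$, to which \eqref{obs} applies. Put
\[
I_j=\int\chi_j(f)|\zeta_j|^2|\nabla f|^2,\qquad I=\int\chi_j(f)|\sigma|^2|\nabla f|^2 .
\]
By \eqref{phase}, $\Re\varphi\,|w_j|^2+2\Re w_j\Re(\bar w_j\varphi)\ge\frac12c_0|w_j|^2$. So the first line of \eqref{Kpsi} contributes at least
\[
c_1\Big(I_j+\varepsilon I+\int\chi_j(f)S^2|\nabla f|^2\Big).
\]
The quadratic term in the second line is at most $C\varepsilon\,\mathsf r^5|\zeta_j|(|\zeta_1|+|\zeta_2|)$ in absolute value. By \eqref{obs}, its integral is at most $C\varepsilon(I_jI)^{1/2}\le c_1I_j+C'\varepsilon^2I$. These constants do not depend on $f$, $p$ or $\varepsilon$, and we take $\varepsilon<c_1/(2C')$.
\end{proof}

\subsection{The closed manifold}

The bundle $\nu\Sigma$ has degree $8\cdot5-2=38$. This is even, so $\nu\Sigma$ is trivial as a real bundle. A tubular neighbourhood of $\Sigma$ in $P$ is thus diffeomorphic to $S^2\times\R^{12}$, and we identify it with an open subset of $S^{14}$.

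Let $\gamma_*$ be the round metric of $S^{14}$. We choose a smooth family of metrics $\gamma_r$, $r>0$, and $R>2$ such that
\begin{itemize}
\item $\gamma_{1+s}=(1+\psi(\cdot,s))g$ near $\Sigma$, for small $|s|$;
\item $\pp_r\gamma_r$ is positive definite except on $\Sigma$ at $r=1$;
\item $\gamma_r=\sinh^2r\,\gamma_*$ for $r$ near $0$ and for $r\ge R$.
\end{itemize}
To do so, extend $(1+\psi(\cdot,0))g$ from a neighbourhood of $\Sigma$ to a metric $\gamma_1$. For small $|s|$ prescribe $\pp_s\gamma_{1+s}=\chi\,\pp_s\psi\,g+(1-\chi)\gamma_*$, where $\chi$ is a cut-off equal to $1$ near $\Sigma$, and recall \eqref{convex}. Then continue the family monotonically down to a small round metric and up to a large one.

Closed hyperbolic $15$-manifolds exist \cite{Bo} and have residually finite fundamental groups. So for any $L>R+2$ there is one containing an embedded ball of radius $L+1$. Let $N$ be this manifold, with the metric in the ball replaced by $dr^2+\gamma_r$. After shrinking $\mathcal U$, it contains $(\mathcal U,G)$.

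\begin{lemma}\label{spheres}
If $L$ is large, every nonconstant harmonic sphere in $N$ is a holomorphic or antiholomorphic map onto $\Sigma$.
\end{lemma}

\begin{proof}
Lift the sphere to the universal cover. This is hyperbolic space with the metric changed in disjoint balls, and we set $r=L+1$ outside them. For every vector field $Y$, the tangential divergence of $Y$ integrates to zero over the sphere. Let $\mathcal A_1$ and $\mathcal A_2$ be the areas of the parts of the sphere in $\{R\le r\le R+1\}$ and in $\{r>R+1\}$.

The Hessian of a Busemann function has trace at least $1$ on every two-plane. Multiplying its gradient by a cut-off which vanishes for $r\le R$ and equals $1$ for $r\ge R+1$, we get $\mathcal A_2\le C\mathcal A_1$.

Next take $Y=h(r)\nabla r$, where $h\ge0$ is smooth, $h=r$ near $0$, $h'\ge0$ on $[0,R]$, $h=1$ on $[R,R+1]$, $h'\ge-h$ on $[R+1,L]$, $|h'|\le Ce^{R-L}$ on $[L,L+1]$, and $h=0$ near $L+1$. The Hessian of $r$ is $\frac12\pp_r\gamma_r\ge0$, and its trace on two-planes is at least $1$ for $r\ge R$. Hence $\mathcal A_1\le Ce^{R-L}\mathcal A_2$.

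For large $L$ both areas vanish, and the sphere lies in one ball $\{r\le R\}$. There $r^2$ is convex, and strictly convex off $\Sigma$. So the sphere is a conformal branched cover of $\Sigma$.
\end{proof}

\section{Weighted estimates on bubble trees}\label{sec-weight}

\subsection{The tree and the weights}

Let $u_n$ be as in Theorem \ref{thm2}. It suffices to prove the conclusion along a subsequence. Apply Proposition \ref{tree} to $u_n(\cdot,0)$. We say that bubble $j$ {\it lies on} bubble $i$ if $\la_j/\la_i\to0$ and $(x_j-x_i)/\la_i$ converges. The limits form the finite set $\ZZ_i\subset\C$ of {\it punctures} of bubble $i$. Put
\begin{equation}\label{finite}
\mathcal F=\Big\{u_\infty(0)+\sum_i[Q_i(z_i)-Q_i(\infty)]\ \Big|\ z_i\in\ZZ_i\cup\{\infty\}\Big\}.
\end{equation}
Fix $\eta>0$, small depending on $N$ and on the cardinality of $\mathcal F$. After a fixed dilation of space and time, we may assume that $u_n$ is defined on $B_2\times(-2\eta,2\eta)$, that \eqref{noneck} holds on $B_2$, and that
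\[
a(0)=1,\qquad|v|\le1,\qquad\operatorname{osc}_{B_2}u_\infty\le\eta .
\]
In particular $|u_n(x,t)-u_n(x,0)|\le2\eta$, so the same tree describes all times. Until Section \ref{sec-end} we assume $m\ge1$.

Set $(x_0,\la_0)=(0,1)$ and define
\begin{equation}\label{weights}
\rho=\min_{0\le i\le m}(\la_i+|x-x_i|),\qquad
\omega_i=\frac{(\la_i\rho)^{1/2}}{\la_i+|x-x_i|},\qquad\omega=\max_{0\le i\le m}\omega_i .
\end{equation}
Since $\omega_i\le\min(\rho/\la_i,\la_i/\rho)^{1/2}$, we have
\begin{equation}\label{summable}
\rho^{1/2}\lesssim\omega\le1\ \mbox{ on }B_2,\qquad\int_{B_2}\omega\rho^{-2}\lesssim1 .
\end{equation}
The $i$-th bubble in \eqref{noneck} has gradient $\lesssim\omega_i^2/\rho$. Hence $u_n$ has small oscillation on balls of radius $c\rho$, for all times together. Lemma \ref{small} and \eqref{interior} give
\begin{equation}\label{rough}
|\nabla^k\pp_t^lu|+|\nabla^k\pp_t^lv|\lesssim\rho^{-k-2l}\quad\mbox{ on }B_{3/2}\times[-\eta,\eta].
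\end{equation}
By Proposition \ref{tree} and Lemma \ref{spheres}, $u_n$ takes values in $\mathcal U$. There are two kinds of blow-up limits.

\medskip
\noindent$\bullet$ {\it Bubble limits.} Fix $i\ge1$, and write $\la=\la_i$, $\ZZ=\ZZ_i$, $z=(x-x_i)/\la$. Then
\begin{equation}\label{frame}
\rho/\la\to\bar\rho:=\min\{1+|z|,\dist(z,\ZZ)\},\qquad\omega^{-1}\le(1+|z|)(\rho/\la)^{-1/2}.
\end{equation}
By \eqref{rough}, $u_n(\cdot,t)\to f_t$ smoothly on compact subsets of $\C\setminus\ZZ$, uniformly for $|t|\le\eta$. Each $f_t$ is a harmonic sphere within $\eta$ of $Q_i$, and $|f_t-f_{t'}|\le|t-t'|$. So the $f_t$ are branched covers of $\Sigma$ with the same orientation. When we study one bubble we assume, after conjugating $z$, that they are holomorphic. If $\omega_i(y_n)\gtrsim1$, then $y_n$ stays in a compact subset of $\C\setminus\ZZ$ in the variable $z$.

\medskip
\noindent$\bullet$ {\it Neck limits.} Let $y_n\in\bar B_1$ with $\omega(y_n)\to0$, and let $|t_n|\le\eta$. Put $r=\rho(y_n)\to0$ and $z=(x-y_n)/r$. For each $i$, either $(\la_i+|y_n-x_i|)/r\to\infty$, or $\la_i/r\to0$ and $x_i$ tends to a point $z_i\ne0$. These points form a nonempty finite set $\ZZ$, and $\rho/r\to\bar\rho:=\dist(z,\ZZ)$. In the two cases respectively,
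\begin{equation}\label{neckweight}
\omega_i/\omega_i(y_n)\to\bar\rho^{1/2}\qquad\mbox{or}\qquad\omega_i/\omega_i(y_n)\to\bar\rho^{1/2}|z_i|/|z-z_i| .
\end{equation}
By \eqref{noneck}, $u_n(\cdot,0)$ tends to a constant on $\C\setminus\ZZ$. The limit of $u_n(\cdot,t_n)$ is a harmonic sphere within $\eta$ of it, hence also constant. It lies on $\Sigma$, by Proposition \ref{tree} applied at the times $t_n$.

\subsection{The normal displacement of a bubble}

\begin{lemma}\label{riccati}
Fix a bubble. Let $\delta=\delta_n\to0$ satisfy either $\delta=\la^2$ or $\delta/\la^2\to\infty$, and assume
\begin{equation}\label{hyp}
\omega\,(\Theta+d^2/\rho^2)\lesssim\delta/\la^2\quad\mbox{ on }B_1\times[-\eta,\eta].
\end{equation}
Let $t_n\to t_*$ in $[-\eta,\eta]$, with $|t_*|<\eta$ if $\delta=\la^2$, and put $f=f_{t_*}$. Then at time $t_n$ the quantity $\pi_{\bar z}/\delta$ is bounded in $W^{1,4}_{\rm loc}(\C\setminus\ZZ)$. Along a subsequence, locally uniformly on $\C\setminus\ZZ$,
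\begin{equation}\label{bbound}
d^2/\delta\to0,\qquad\pi_{\bar z}/\delta\to b,\qquad\mbox{where }\ |f_z||b|\lesssim(1+|z|)\bar\rho^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} In the variable $z$, \eqref{hyp} and \eqref{frame} give
\begin{equation}\label{hypz}
|\pi_z||\pi_{\bar z}|\lesssim\delta(1+|z|)(\rho/\la)^{-1/2},\qquad d^2\lesssim\delta(1+|z|)(\rho/\la)^{3/2}.
\end{equation}
By \eqref{chart}, $|\Delta_z\pi^\alpha|+|\Delta_zs|\lesssim\delta$ on compact subsets of $\C\setminus\ZZ$. The first bound in \eqref{hypz} controls $\pi_{\bar z}/\delta$ away from the critical points of $f$. The Cauchy--Pompeiu formula controls it near them, and elliptic estimates give the $W^{1,4}$ bound. This proves the assertions about $b$. Let $k\ge1$ be the local degree of $f$ at $\infty$, and $e\ge1$ that at a puncture $z_0$. With $p=f(\infty)$, we record
\begin{equation}\label{ends}
|b|\lesssim|z|^{k+3/2},\quad\dist(f,p)\lesssim|z|^{-k}\ \mbox{ near }\infty;\qquad|b|\lesssim|z-z_0|^{1/2-e}\ \mbox{ near }z_0 .
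\end{equation}

Likewise, in adapted charts, $(\pi^2,\dots,\pi^7)/\sqrt\delta$ converges to a holomorphic section $\sigma$ of $f^*\nu\Sigma$, and $s/\sqrt\delta$ converges to a harmonic function $S$. By \eqref{hypz} both extend across $\ZZ$, and $|\sigma|+|S|\lesssim(1+|z|)^{5/4}$. We must show that they vanish. By Proposition \ref{coercive} and analyticity, it suffices to prove $\DD(\sigma,S)=0$.

{\bf Step 2.} Use \eqref{killing} with the Killing field belonging to $p$ and with $\vartheta=\xi_L(z)$. Divide by $\delta$, let $n\to\infty$, and then let $L\to\infty$. In the first term $\psi=o(\delta)$, so by \eqref{flux} and \eqref{ends} that term is $O(L^{5/2-4k})+o(1)$. In the third term, discs of radius $r$ about the punctures contribute $O(r^{3/2})+o(1)$, by \eqref{hypz} and the energy bound. So that term tends to $\frac12\DD(\sigma,S)$. If $\delta/\la^2\to\infty$, the middle term is $O(L^2\la^2/\delta)$, and we are done.

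{\bf Step 3.} Let $\delta=\la^2$, and write $t=t_n+\la\theta$. Since $|v|\le1$, the normal coordinates divided by $\la$ are Lipschitz in $\theta$. Steps 1 and 2 therefore give limits $\sigma(\theta),S(\theta)$ for all $\theta\in\R$, along the same map $f$ and with uniform bounds. On the support of $\xi_L$ we have $d\lesssim_L\la$, so
\[
a(1+\psi)\,g(K,\pp_t\pi)=\pp_\theta\big(F(\pi)/\la\big)+o(1).
\]
Hence, in the sense of distributions on $\R$,
\[
X'=-\tfrac12\DD(\sigma,S),\qquad\mbox{where }\ X(\theta)=\int_\C dF(\sigma(\theta)).
\]
This integral converges because $|dF|\lesssim(1+|z|)^{-5}$ along $f$. The sections $\sigma(\theta)$ lie in a finite-dimensional space, so Proposition \ref{coercive} gives $X^2\le C_f\DD$. Thus $X'\le-X^2/(2C_f)$ on the whole line. This forces $X\equiv0$, and then $\DD\equiv0$.
\end{proof}

\subsection{The weighted bounds}

\begin{prop}\label{apriori}
On $B_1\times[-\eta,\eta]$ we have
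\begin{equation}\label{main}
\Theta+d^2/\rho^2\lesssim\omega^{-1},\qquad|\nabla u|\lesssim\omega/\rho .
\end{equation}
\end{prop}

\begin{proof}
Suppose that the maximum $M_n$ of $\omega(\Theta+d^2/\rho^2)$ over $\bar B_1\times[-\eta,\eta]$ tends to infinity, and let it be attained at $(y_n,t_n)$. By \eqref{rough}, $\rho(y_n)\to0$, so $\omega_0(y_n)\to0$.

{\bf Case 1: $\omega_i(y_n)\gtrsim1$ for some $i\ge1$.} Put $\delta=M_n\la_i^2$. This is comparable to the value of $\rho^2\Theta+d^2$ at $(y_n,t_n)$, so it tends to zero. Lemma \ref{riccati} gives $d^2/\delta\to0$. Hence $b\not\equiv0$, and $D_zb=0$ by \eqref{system}. Let $Y$ be a holomorphic section of $\operatorname{Hom}(T\Sigma,TP|_\Sigma)$ vanishing at $p=f(\infty)$. The function $\langle b,Y(f)f_z\rangle$ is antiholomorphic on $\C\setminus\ZZ$. By \eqref{bbound}, its singularities are removable and it tends to zero at infinity. So it vanishes. Lemma \ref{sections} then gives $b\equiv0$, a contradiction.

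{\bf Case 2: $\omega(y_n)\to0$.} Pass to the neck limit, and let $\delta=M_nr^2/\omega(y_n)$. This is the value of $r^2\Theta+d^2$ at $(y_n,t_n)$, so $r^2\ll\delta\to0$. Let $\bar\omega$ be the limit in \eqref{neckweight} for an index with $\omega_i(y_n)=\omega(y_n)$. On compact subsets of $\C\setminus\ZZ$, in one adapted chart,
\[
|\pi_z||\pi_{\bar z}|+d^2/\bar\rho^2\le(1+o(1))\,\delta/\bar\omega,\qquad|\Delta_z\pi^\alpha|+|\Delta_zs|\lesssim\delta,\qquad\nabla_zu\to0 .
\]
Therefore the functions $\pi^\alpha_z\overline{\pi^\beta_{\bar z}}/\delta$ converge to holomorphic functions of size $O(1/\bar\omega)$. The functions $(\pi^2,\dots,\pi^7,s)/\sqrt\delta$ converge to harmonic functions of size $O(\bar\rho\,\bar\omega^{-1/2})$. Not all of these limits vanish at $0$.

Since $1/\bar\omega\lesssim\bar\rho^{1/2}+\bar\rho^{-1/2}$, the former limits are constant, and the latter are affine and vanish on $\ZZ$. Moreover, either $1/\bar\omega\lesssim|z|^{-1/2}$ at infinity, or $1/\bar\omega\lesssim|z-z_i|^{1/2}$ near $z_i$. In both cases all the limits vanish, a contradiction. This proves the first bound.

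Now suppose that the maximum of $\rho|\nabla u|/\omega$, attained at $(y_n,t_n)$, tends to infinity. By \eqref{rough}, $\omega(y_n)\to0$, and we pass to the neck limit. Put $\kappa=r|\nabla u(y_n,t_n)|\gg\omega(y_n)$. The first bound, \eqref{chart} and \eqref{summable} give, on compact sets,
\[
|\pi_z||\pi_{\bar z}|+d^2+|\Delta_z\pi^\alpha|+|\Delta_zs|\lesssim r^2/\omega(y_n)\lesssim\omega(y_n)^3=o(\kappa^2).
\]
So $s/\kappa\to0$ in $C^1_{\rm loc}$, and $(\pi-\pi(y_n,t_n))/\kappa$ converges in $C^1_{\rm loc}$ to a nonconstant harmonic function $h:\C\setminus\ZZ\to\C^7$ with $|h_z||h_{\bar z}|=0$. Thus $h$ is holomorphic or antiholomorphic. By \eqref{neckweight}, $|\nabla h|\lesssim\bar\rho^{-3/2}+\bar\rho^{-1/2}$. Hence $h$ has removable singularities and sublinear growth, which is impossible.
\end{proof}

From now on, Lemma \ref{riccati} applies to every bubble with $\delta=\la^2$. Since it holds along all sequences of times, we have
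\begin{equation}\label{quiet}
d=o(\la),\qquad\pi_{\bar z}=O(\la^2)\quad\mbox{ locally uniformly on }(\C\setminus\ZZ)\times(-\eta,\eta).
\end{equation}

\section{Regularity in time of the velocity}\label{sec-time}

Write $\mathsf D_hv(t)=v(t+h)-2v(t)+v(t-h)$.

\begin{prop}\label{zygmund}
For $|t|\le\eta/2$ and $0<h\le\eta/4$, we have $\|\mathsf D_hv(t)\|_{L^2(B_{1/2})}\lesssim h$.
\end{prop}

\begin{proof}
Put $\vartheta=\xi(2\,\cdot)$ and $(A,A')=\int\vartheta a\,A\cdot A'$, with seminorm $\|\cdot\|$. We first show that
\begin{equation}\label{hankel}
(v(t),v(t'))=\big\|v\big(\tfrac{t+t'}2\big)\big\|^2+O(|t-t'|^2)\quad\mbox{ for }|t|,|t'|\le\eta .
\end{equation}
In the ambient space the flow reads $av=\Delta u+\nu$, where $\nu$ is normal to $N$ and quadratic in $\nabla u$. Hence $a\pp_tv=\Delta v+\pp_t\nu$. By \eqref{rough} and \eqref{main},
\[
|\nu|+|\pp_t\nu|\lesssim|\nabla u|^2+|\nabla u||\nabla v|\lesssim\omega\rho^{-2}.
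\]
Let primes denote evaluation at time $t'$. Let $\Pi$ be the tangential projection at $u$, and $\mathrm{II}$ the second fundamental form. Differentiating $\Pi\nu=0$ in time, and using $|v'-\Pi v'|\lesssim|u-u'|\le|t-t'|$, we find
\[
\pp_t\nu\cdot v'=-\nu\cdot\mathrm{II}_u(v,\Pi v')+O\big(|t-t'|\,\omega\rho^{-2}\big).
\]
Since $\mathrm{II}$ is symmetric and $|\nu-\nu'|\lesssim|t-t'|\,\omega\rho^{-2}$, it follows that
\[
|\pp_t\nu\cdot v'-(\pp_t\nu)'\cdot v|\lesssim|t-t'|\,\omega\rho^{-2}.
\]
Also $\int\vartheta(\Delta v\cdot v'-\Delta v'\cdot v)=\int\nabla\vartheta\cdot(v\cdot\nabla v'-v'\cdot\nabla v)=O(|t-t'|)$, because $\rho\gtrsim1$ on the support of $\nabla\vartheta$. With \eqref{summable} we get $|(\pp_t-\pp_{t'})(v(t),v(t'))|\lesssim|t-t'|$. Integrating along $t+t'=\mathrm{const}$ gives \eqref{hankel}.

Put $W=\mathsf D_hv$. By \eqref{hankel}, $(W(t_1),W(t_2))$ depends only on $t_1+t_2$, up to $O(h^2)$, when $|t_1-t_2|\le h$. Hence
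\[
(W(t),\mathsf D_hW(t))=\|W(t+h/2)-W(t-h/2)\|^2+O(h^2)\ge-Ch^2 .
\]
Since $\mathsf D_{2h}=(4+\mathsf D_h)\mathsf D_h$, we obtain $\|\mathsf D_{2h}v(t)\|^2\ge16\|\mathsf D_hv(t)\|^2-Ch^2$. So $\beta(h)=h^{-2}\|\mathsf D_hv(t)\|^2$ satisfies $\beta(h)\le\frac14\beta(2h)+C$. It is bounded for $\eta/4\le h\le\eta/2$, and iteration finishes the proof.
\end{proof}

\section{Reduced equations}\label{sec-red}

Throughout this section we fix a bubble, use its variable $z$, and take times in $[-\eta/2,\eta/2]$. Our aim is the following.

\begin{prop}\label{rest}
$v\to0$ locally uniformly on $(\C\setminus\ZZ)\times[-\eta/4,\eta/4]$.
\end{prop}

\subsection{The limiting velocity}

For a holomorphic cover $f$, let $\HH_f$ be the finite-dimensional space of holomorphic sections of $f^*T\Sigma$ over $S^2$. Take $B$ and $\mu$ from Lemma \ref{sections} with $p=f(\infty)$. We give $\HH_f$ the real inner product
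\[
(V,W)_f=\Re\int_\C\mu(f)\langle V,W\rangle ,
\]
which is finite by \eqref{B}.

\begin{lemma}\label{tangent}
Let $t_n\to t_*$ and $f=f_{t_*}$. Along a subsequence, $v(t_n)\to V$ and $\pi_{\bar z}(t_n)/\la^2\to b$ locally uniformly on $\C\setminus\ZZ$, where
\begin{equation}\label{limit}
V\in\HH_f,\qquad4D_zb=V,\qquad|f_z||b|\lesssim(1+|z|)\bar\rho^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The convergence follows from \eqref{rough} and Lemma \ref{riccati}. For $\epsilon>0$, let $V_\epsilon$ be a limit of
\[
\frac{u(t_n+\epsilon\la)-u(t_n-\epsilon\la)}{2\epsilon\la}=v(t_n)+\frac1{2\epsilon\la}\int_0^{\epsilon\la}\mathsf D_hv(t_n)\,dh .
\]
By \eqref{quiet}, $V_\epsilon$ is tangent to $\Sigma$ and holomorphic. It is bounded, so it belongs to $\HH_f$. Passing from $x$ to $z$ divides $L^2$ norms by $\la$, so Proposition \ref{zygmund} gives $\|V-V_\epsilon\|_{L^2(\C)}\lesssim\epsilon$. Hence $V\in\HH_f$. The equation for $b$ follows from \eqref{system} and \eqref{quiet}.
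\end{proof}

For a puncture $z_0$ write $\Res_{z_0}h=\lim_{r\to0}\oint_{|z-z_0|=r}h\,d\bar z$. Let $(V,b)$ satisfy \eqref{limit}, so that \eqref{ends} holds, and let $W\in\HH_f$. Since $BW$ is holomorphic, $4\pp_z\langle b,BW\rangle=\mu(f)\langle V,W\rangle$. By \eqref{B} and \eqref{ends}, the boundary term on $|z|=L$ is $O(L^{5/2-3k})$. Stokes' theorem gives
\[
\int_\C\mu(f)\langle V,W\rangle=-2i\sum_{z_0\in\ZZ}\Res_{z_0}\langle b,BW\rangle .
\]
Use an adapted chart near $f(z_0)$. Since $|f-f(z_0)|\,|b|\lesssim|z-z_0|^{1/2}$, we may freeze the metric and $B$ at $f(z_0)$ in the residue. Thus
\begin{equation}\label{reduced}
(V,W)_f=2\sum_{z_0\in\ZZ}\Im\sum_{\alpha=1}^7c_\alpha(z_0)\Res_{z_0}\big(b^\alpha\overline{W^1}\big),\qquad c_\alpha(z_0)=\langle\pp_\alpha,B\pp_1\rangle\big|_{f(z_0)} .
\end{equation}
These residues exist because $\pp_zb^\alpha=O(|z-z_0|^{-1/2})$. By \eqref{B}, {\it the coefficient $c_1$ is real}. The right side of \eqref{reduced} is the force exerted by the smaller bubbles.

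\subsection{Reciprocity at a puncture}

Fix a puncture $z_0$ and an adapted chart, of a size depending only on $N$, centred at $f_0(z_0)$.

\begin{lemma}\label{green}
Let $A,\tilde A,h$ be given by one of the following:
\begin{itemize}
\item[(a)] $A=\pi^\alpha(t_1)$, $\tilde A=1$, $h=1$;
\item[(b)] $A=\pi^\alpha(t_1)-\pi^\alpha(t_3)$, $\tilde A=\overline{\pi^1(t_2)-\pi^1(t_3)}$, and $h>0$ with $h\ge|t_1-t_3|+|t_2-t_3|$.
\end{itemize}
Then for small fixed $r$, uniformly in the times as $n\to\infty$,
\[
\oint_{|z-z_0|=r}\big(\tilde AA_{\bar z}\,d\bar z+A\tilde A_z\,dz\big)=\la^2h\,\big(O(r^{3/2})+o(1)\big).
\]
\end{lemma}

\begin{proof}
Among the bubbles that lie on ours at $z_0$, let $J$ index those that lie on no other one of them. Put
\[
\vartheta=1-\sum_{j\in J}\xi_L\big((x-x_j)/\la_j\big).
\]
By \eqref{orth}, the cut-offs have disjoint supports for large $n$. Fix $L$ so large that, for $j\in J$, all punctures of bubble $j$ lie in $B_{L/2}$ and $Q_j$ is close to $Q_j(\infty)$ outside $B_L$. Let $D_r=\{|z-z_0|<r\}$. By \eqref{noneck}, for small $r$ the set $D_r\cap\operatorname{supp}\vartheta$ is mapped into the chart at all times.

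Let $\Omega=\tilde A\,{*dA}-A\,{*d\tilde A}$. Green's formula reads
\begin{equation}\label{G1}
\oint_{\pp D_r}\Omega=\int_{D_r}\vartheta\,(\tilde A\Delta A-A\Delta\tilde A)+\int_{D_r}d\vartheta\wedge\Omega .
\end{equation}
Since $*dz=-i\,dz$, we have the two expressions
\begin{equation}\label{G2}
\Omega=-i\,d(A\tilde A)+2i\big(\tilde AA_{\bar z}\,d\bar z+A\tilde A_z\,dz\big)=i\,d(A\tilde A)-2i\big(\tilde AA_z\,dz+A\tilde A_{\bar z}\,d\bar z\big).
\end{equation}
By the first, the left side of \eqref{G1} is $2i$ times the integral in the statement.

By \eqref{chart} and \eqref{main}, $|\Delta_x\pi^\alpha|\lesssim1/\omega$. In case (b) we have $|A|+|\tilde A|\lesssim h$. So by \eqref{frame}, the first integral on the right of \eqref{G1} is $O(\la^2hr^{3/2})$ in both cases.

The last integral is a sum over annuli, one for each $j\in J$. On such an annulus use the first expression in \eqref{G2} if bubble $j$ is holomorphic, and the second if it is antiholomorphic. The exact form contributes nothing, since $\vartheta$ is constant on each boundary circle. By \eqref{quiet} for bubble $j$, the remainder contributes $O(\la_j^2h)=o(\la^2h)$.
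\end{proof}

\subsection{The bubble does not move}

\begin{lemma}\label{static}
The map $f_t$ is independent of $t\in[-\eta/2,\eta/2]$.
\end{lemma}

\begin{proof}
As functions of $(z,t)$, $v$ converges weakly to $\pp_tf_t$, and $\pi_{\bar z}/\la^2$ converges weakly to some $b$. The equation and the bound in \eqref{limit} pass to weak limits. So for almost every $t$, the pair $(V,b)=(\pp_tf_t,b(t))$ satisfies \eqref{limit} with $f=f_t$. The functions $\pi_{\bar z}/\la^2$ are equicontinuous in $z$, so Lemma \ref{green}(a) also passes to the limit. It gives $\Res_{z_0}b^\alpha=0$ for almost every $t$.

The Taylor coefficients of $f^1_t$ at $z_0$ are Lipschitz in $t$, and a Lipschitz function has zero derivative almost everywhere on its zero set. Hence for almost every $t$,
\[
V^1(z)=V^1(z_0)+O(|z-z_0|^e),
\]
where $e$ is the local degree of $f_t$ at $z_0$. By \eqref{ends}, $\Res_{z_0}(b^\alpha\overline{V^1})=0$. Now \eqref{reduced} with $W=V$ gives $V=0$.
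\end{proof}

Lemma \ref{static} shows only that $v$ tends to zero weakly in time. It remains to exclude short bursts of velocity.

\begin{proof}[Proof of Proposition \ref{rest}]
Write $f=f_t$. Fix a closed disc in $\C\setminus\ZZ$, and let $V_n(t)\in\HH_f$ be the orthogonal projection of $v(t)$ onto $\HH_f$ in $L^2$ of this disc. By Lemma \ref{tangent}, $v-V_n\to0$ locally uniformly on $\C\setminus\ZZ$, uniformly in $t$. Put $U_n(t)=\int_0^tV_n$. By Lemma \ref{static}, $U_n\to0$ uniformly.

We claim that for any sequences of times with $|t_1-t_3|+|t_2-t_3|\le h_n$, where $0<h_n\to0$,
\begin{equation}\label{recip}
\big(V_n(t_1)-V_n(t_3),\,U_n(t_2)-U_n(t_3)\big)_f=\big(V_n(t_2)-V_n(t_3),\,U_n(t_1)-U_n(t_3)\big)_f+o(h_n).
\end{equation}
Let $(V^{(l)},b_l)$ be the limits given by Lemma \ref{tangent} at the times $t_l$. For $l=1,2$ let $W_l\in\HH_f$ be the limit of $(U_n(t_l)-U_n(t_3))/h_n$, which is also the limit of $(u(t_l)-u(t_3))/h_n$. At a puncture $z_0$ put
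\[
R^\alpha_{12}=\Res_{z_0}\big((b_1-b_3)^\alpha\,\overline{W_2^1}\big),\qquad
R^\alpha_{21}=\Res_{z_0}\big((b_2-b_3)^\alpha\,\overline{W_1^1}\big).
\]
Divide Lemma \ref{green}(b) by $\la^2h_n$, let $n\to\infty$, and then let $r\to0$. Since $W_1^\alpha=0$ for $\alpha\ne1$, we obtain
\[
R^1_{12}=-\overline{R^1_{21}},\qquad R^\alpha_{12}=0\quad(\alpha\ne1).
\]
Exchanging $t_1$ and $t_2$ gives $R^\alpha_{21}=0$ for $\alpha\ne1$. As $c_1$ is real, \eqref{reduced} yields
\[
(V^{(1)}-V^{(3)},W_2)_f=(V^{(2)}-V^{(3)},W_1)_f .
\]
This proves \eqref{recip}. By Lemma \ref{linear} in the Appendix, $V_n\to0$ uniformly on $[-\eta/4,\eta/4]$.
\end{proof}

\section{Completion of the proof}\label{sec-end}

\subsection{Proof of Theorem \ref{thm2}}

We keep the normalizations of Section \ref{sec-weight}, and now allow $m=0$. Let $I=(-\eta/4,\eta/4)$. For a small constant $c>0$ put
\[
\mathcal T_n=\{x\in B_1\mid\omega_i(x)\ge c\ \mbox{ for some }i\ge1\}.
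\]
By Proposition \ref{rest}, $v\to0$ uniformly on $\mathcal T_n\times I$. So we may assume $0\notin\mathcal T_n$. Let $\mathcal O_n$ be the component of $B_1\setminus\mathcal T_n$ containing $0$.

For $x\in\mathcal O_n$, $i\ge1$ and large $n$, the point $(x-x_i)/\la_i$ either has modulus at least $c^{-1/2}$ or lies within $5c$ of $\ZZ_i$. If $c$ is small, \eqref{noneck} shows that $u_n(\mathcal O_n\times I)$ lies within $3\eta$ of the finite set $\mathcal F$ in \eqref{finite}. This image is connected. By the choice of $\eta$, it lies in a ball of radius $\epsilon_0$.

Hence $\mathcal G=e^{A_0\phi}|v|^2$ satisfies \eqref{subcal} on $\mathcal O_n\times I$. There are $\epsilon_n\to0$ with $\mathcal G<\epsilon_n$ on $(\pp\mathcal O_n\cap B_1)\times I$. The function $(\mathcal G-\epsilon_n)_+$, extended by zero, is then a subsolution of $a_n\pp_t-\Delta$ on $B_1\times I$. The mean value inequality gives
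\[
|v(0,0)|^2\lesssim\epsilon_n+\iint_{B_1\times I}|v|^2\to0 . \eqno\qed
\]

\subsection{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}

Let $T\in(0,\infty]$ be the maximal time of smooth existence, and put $\kappa(t)=\min\{1,T-t\}$.

{\bf Step 1.} We claim that
\begin{equation}\label{slow}
\kappa(t)\|v(t)\|_{L^\infty(\M)}\to0\quad\mbox{ as }t\to T .
\end{equation}
Otherwise $\kappa(t_n)\|v(t_n)\|_\infty\ge\theta>0$ for some $t_n\to T$. Let $t_n'$ maximize
\[
\big(\tfrac12\kappa(t_n)-|t-t_n|\big)\,\|v(t)\|_\infty\quad\mbox{ over }|t-t_n|\le\tfrac12\kappa(t_n).
\]
Put $M_n=\|v(t_n')\|_\infty=|v(y_n,t'_n)|$ and $r_n^2=\theta/(4M_n)$. The first factor is at least $2r_n^2$ at $t'_n$. Hence $r_n\le1/2$, and $|v|\le2M_n$ for $|t-t_n'|\le r_n^2$.

In isothermal coordinates near the limit of $y_n$, consider $u_n(x,t)=u(y_n+r_nx,t_n'+r_n^2t)$ on a small fixed cylinder. The energies are bounded, $|\pp_tu_n|\le\theta/2$, and $|\pp_tu_n(0,0)|=\theta/4$. Since $\int_0^T\!\int_\M|v|^2\le E[u_0]$ and this integral is scale invariant, $\iint|\pp_tu_n|^2\to0$. This contradicts Theorem \ref{thm2}.

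{\bf Step 2.} Let $\Lambda(t)=\max\{\kappa(t)^{-1/2},\sup_{t'\le t}\|\nabla u(t')\|_\infty\}$. Apply \eqref{interior} on backward cylinders of radius $c/\Lambda(t)$. By \eqref{slow}, $\|\nabla v(t)\|_\infty=o(\Lambda/\kappa)$ as $t\to T$. So for every $\epsilon>0$,
\begin{equation}\label{gronwall}
\|\nabla u(t)\|_\infty\le C_\epsilon+\epsilon\int_0^t\frac{\Lambda}{\kappa}\,dt' .
\end{equation}
Suppose that $T<\infty$. Gronwall's inequality with $\epsilon=1/4$ gives $\Lambda\lesssim(T-t)^{-1/2}$ near $T$. Then \eqref{gronwall} gives $\|\nabla u(t)\|_\infty=o((T-t)^{-1/2})$. On the other hand, $\nabla u$ is unbounded as $t\to T$. The Bochner inequality
\[
(\pp_t-\Delta_\M)|\nabla u|^2\le C(1+|\nabla u|^2)^2
\]
and the maximum principle then imply $1+\|\nabla u(t)\|_\infty^2\gtrsim(T-t)^{-1}$. This contradiction proves Theorem \ref{thm1}.

Now $T=\infty$ and $\kappa=1$. The first assertion of Corollary \ref{cor} is \eqref{slow}. By \eqref{gronwall}, $\Lambda(t)\le C'_\epsilon e^{\epsilon t}$ for every $\epsilon>0$, which is the second. \qed

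\appendix

\section{A finite-dimensional lemma}

\begin{lemma}\label{linear}
Let $\HH$ be a finite-dimensional real inner product space. Let $V_n:[-\eta/2,\eta/2]\to\HH$ be continuous and uniformly bounded. Suppose that $U_n=\int_0^tV_n$ tends to zero uniformly, and that \eqref{recip} holds for all sequences of times as stated there. Then $V_n\to0$ uniformly on $[-\eta/4,\eta/4]$.
\end{lemma}

\begin{proof}
Take $|t_n|\le\eta/4$. Let $m_n(h)$ be the mean of $V_n$ over $[t_n,t_n+h]$, with $m_n(0)=V_n(t_n)$.

{\bf Step 1.} We show that
\begin{equation}\label{mart}
\big(m_n(h_n')-m_n(h_n),\,m_n(h_n)\big)\to0\quad\mbox{ whenever }0\le h_n'\le h_n,\quad 0<h_n\to0 .
\end{equation}
Let $t_n'\in[t_n,t_n+h_n]$. Along a subsequence, $V_n(t'_n)\to V_*$, and $(U_n(t_n'+h_n\theta)-U_n(t_n'))/h_n$ converges locally uniformly to a Lipschitz function $U$ on $\R$. Take $t_3=t_n'$ in \eqref{recip} and pass to the weak limit. For almost all $\theta_1,\theta_2$ we get
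\[
(U'(\theta_1)-V_*,U(\theta_2))=(U'(\theta_2)-V_*,U(\theta_1)).
\]
Let $\mathcal K$ be the span of the values of $U$, and $\mathsf P$ the orthogonal projection onto it. Choose values of $\theta_2$ for which the vectors $U(\theta_2)$ form a basis of $\mathcal K$. This shows that $U'=\mathsf PV_*+\mathsf AU$ for a linear map $\mathsf A$ of $\mathcal K$, and the identity then says that $\mathsf A$ is symmetric.

Thus $U'$ is a bounded solution of $U''=\mathsf AU'$ on $\R$. It must be a constant $m$ with $\mathsf Am=0$. Since $U(0)=0$, we have $m=\mathsf PV_*$, and so $(V_*-m,m)=0$. As $U$ is linear, $m=\lim m_n(h_n)$. We conclude that $(V_n(t)-m_n(h_n),m_n(h_n))\to0$ uniformly for $t\in[t_n,t_n+h_n]$. Averaging in $t$ gives \eqref{mart}.

{\bf Step 2.} Suppose that $|V_n(t_n)|^2\to\beta>0$. Since $U_n\to0$, there are $\eta_n\to0$ with $m_n(\eta_n)\to0$. Let $k=\dim\HH+1$. By continuity there are
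\[
\eta_n>h_n^1>\dots>h_n^k>0\quad\mbox{ with }\quad|m_n(h_n^l)|^2=\frac{l\beta}{k+1}.
\]
Let $m^l=\lim m_n(h_n^l)$ and $m^0=0$. By \eqref{mart}, $(m^{l'},m^l)=|m^l|^2$ for $l\le l'$. So the $k$ vectors $m^l-m^{l-1}$ are nonzero and mutually orthogonal, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, {\it Comm. Pure Appl. Math.} 20 (1967).

\bibitem{Bo} A. Borel, Compact Clifford--Klein forms of symmetric spaces, {\it Topology} 2 (1963).

\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, {\it J. Differential Geom.} 36 (1992).

\bibitem{Co} M. J. Colbrook, Harmonic spheres and singularities of critical wave maps, arXiv:2612.25611.

\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, {\it Invent. Math.} 219 (2020).

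\bibitem{DT} W. Ding and G. Tian, Energy identity for a class of approximate harmonic maps from surfaces, {\it Comm. Anal. Geom.} 3 (1995).

\bibitem{ES} J. Eells and J. H. Sampson, Harmonic mappings of Riemannian manifolds, {\it Amer. J. Math.} 86 (1964).

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, {\it Comm. Math. Phys.} 300 (2010).

\bibitem{He} F. H\'elein, {\it Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

\bibitem{JK} W. J\"ager and H. Kaul, Uniqueness and stability of harmonic maps and their Jacobi fields, {\it Manuscripta Math.} 28 (1979).

\bibitem{JLS} J. Jendrej, A. Lawrie and W. Schlag, Continuous in time bubble decomposition for the harmonic map heat flow, arXiv:2304.05927.

\bibitem{KM} K. Kim and F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation, {\it Comm. Pure Appl. Math.} 78 (2025).

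\bibitem{LW} F. Lin and C. Wang, Energy identity of harmonic map flows from surfaces at finite singular time, {\it Calc. Var. Partial Differential Equations} 6 (1998).

\bibitem{Q} J. Qing, On singularities of the heat flow for harmonic maps from surfaces into spheres, {\it Comm. Anal. Geom.} 3 (1995).

\bibitem{QT} J. Qing and G. Tian, Bubbling of the heat flows for harmonic maps from surfaces, {\it Comm. Pure Appl. Math.} 50 (1997).

\bibitem{RS} P. Rapha\"el and R. Schweyer, Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow, {\it Comm. Pure Appl. Math.} 66 (2013).

\bibitem{Ru} M. Rupflin, Low energy levels of harmonic maps into analytic manifolds, arXiv:2303.00389.

\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746.

\bibitem{SU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, {\it Ann. of Math.} 113 (1981).

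\bibitem{Sa} D. Samuelian, Nonexistence of finite-time blow-up for the equivariant harmonic map heat flow from $B^2$ to $S^2$, arXiv:2606.24555.

\bibitem{Sc} R. Schoen, Analytic aspects of the harmonic map problem, in {\it Seminar on nonlinear partial differential equations}, Springer, 1984.

\bibitem{Si} L. Simon, Schauder estimates by scaling, {\it Calc. Var. Partial Differential Equations} 5 (1997).

\bibitem{SW} C. Song and A. Waldron, Harmonic map flow for almost-holomorphic maps, arXiv:2009.07242.

\bibitem{ST} J. Sterbenz and D. Tataru, Regularity of wave-maps in dimension $2+1$, {\it Comm. Math. Phys.} 298 (2010).

\bibitem{St} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, {\it Comment. Math. Helv.} 60 (1985).

\bibitem{To1} P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, {\it Ann. of Math.} 159 (2004).

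\bibitem{To2} P. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow, {\it Math. Z.} 247 (2004).

\bibitem{To3} P. Topping, Bubbling of almost-harmonic maps between 2-spheres at points of zero energy density, in {\it Variational problems in Riemannian geometry}, Birkh\"auser, 2004.

\bibitem{Wa} A. Waldron, Long-time existence for Yang--Mills flow, {\it Invent. Math.} 217 (2019).

\bibitem{WWZ} W. Wang, D. Wei and Z. Zhang, Energy identity for approximate harmonic maps from surfaces to general targets, {\it J. Funct. Anal.} 272 (2017).

\end{thebibliography}

\end{document}
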